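\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rank}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\w}{\omega}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\eop}{\hfill$\square$\vspace{2mm}}

\begin{document}

\begin{center}
\LARGE\textbf{Modifications of curves and Artin's conjecture for non-commutative surfaces with a point}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

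\begin{abstract}
Artin conjectured that a non-commutative projective surface is birationally ruled or birationally PI. We prove this for every smooth non-commutative projective surface which has a point module and no strange points. No anticanonical curve is assumed. We construct one, by counting the modifications of a general curve module along its points and proving a functional equation for the count. The count also applies to fat points, and shows that such a surface is birationally PI unless its canonical degree is negative.
\end{abstract}

The base field $k$ is algebraically closed, uncountable and of characteristic zero. ``Very general'' means outside a countable union of proper closed subsets.

\section{Introduction}

Let $A$ be a noetherian connected graded domain of Gelfand-Kirillov dimension three, and let $D=Q(A)_0$ be its function division ring. Artin's conjecture [A97], in the form used in [C] and [CN], says that either $D$ is finite over its centre ($A$ is \emph{birationally PI}), or $D$ is the function division ring of a non-commutative ruled surface ($A$ is \emph{birationally ruled}). Since [ATV], the main tool for studying $A$ has been the moduli of its point modules. Chan [C] extended this tool to fat points and showed that a surface with a two-dimensional family of them is birationally PI. The difficulty in the conjecture lies with the surfaces which have few points.

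In the known examples which are not birationally PI, the points form an anticanonical curve. This is so for the planes of [ATV], and for the ruled surfaces and blowups of Van den Bergh [VdB01], [VdB12], whose birational geometry was worked out by Rains [R]. The elliptic algebras of [RSS] have such a curve by definition. The usual explanation is that these surfaces deform Poisson surfaces. An abstract surface comes with no Poisson bracket, however, and nothing obvious prevents it from being of general type while carrying a single curve of points. Chan and Nyman [CN] gave axioms for abstract smooth surfaces, and constructed a fibration once a suitable rational curve is given.

We work with the smooth projective surfaces of [CN]. A 0-dimensional module is called \emph{strange} if it has non-zero intersection number with some torsion module. Our main result, theorem~\ref{tmain}, states that \emph{a smooth projective surface with no strange points and at least one point module is birationally PI or birationally ruled}. The key step, theorem~\ref{tcount}, allows fat points of any multiplicity. It shows that if the surface has a point and is not birationally PI, then all its points have the same multiplicity and its canonical degree is negative. So for surfaces of non-negative canonical degree, one fat point does the work of the two-dimensional family in [C].

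The idea is to take a general curve module $M$ and count its submodules of finite colength. Locally, the count is a product of explicit factors, one for each point of $M$. Globally, it is a Chern number of a moduli space of curves, so it is polynomial in the colength, and Serre duality makes this polynomial symmetric. The centre of symmetry is determined by the canonical degree of $M$. Comparing the two descriptions shows that the curve of points is anticanonical. We then show that the modules which look numerically like the ideal of a point form a commutative rational surface, and we transport a ruling from it.

Several ingredients have ancestors. The local algebras are of the kind studied in [VV]. The Chern class calculation is modelled on the formula for the diagonal of a moduli space in [ES], and the functional equation on that for stable pairs in [PT]. Moduli of rank one modules on quantum planes, with their Poisson structures, were constructed in [NS]. Rains [R] observed that the known rational surfaces share their derived categories with commutative ones once the structure sheaf is removed.

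We do not prove the whole conjecture. Among smooth projective surfaces, we leave open those with strange points, those with no points, and those of negative canonical degree whose points are all fat.

Section~\ref{smoduli} constructs moduli of rank one modules. Section~\ref{slocal} contains the local count, section~\ref{sbertini} produces a general curve, and section~\ref{scount} contains the global count. The commutative surface appears in section~\ref{ssurface} and the ruling in section~\ref{sruled}.

\section{Smooth surfaces and modules of rank one}\label{smoduli}

In this section, we fix notation and construct the moduli spaces needed later.

We assume that $\Proj A$ is a \emph{smooth projective surface} in the sense of [CN, section~4]. Thus $A$ is a strongly noetherian domain generated in degree one, and $\Proj A$ has homological dimension two. Also, $A$ has an Auslander balanced dualising complex $\w[3]$, with $\w$ invertible on $\Proj A$, and $A$ is Macaulay for Gelfand-Kirillov dimension.

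Modules are right modules. Let $X$ be the category of noetherian objects of $\Proj A$ and $\OO$ the image of $A$. Localisation gives an exact functor $F\mapsto F_\eta$ from $X$ to $D$-vector spaces. We put $\rk F=\dim_DF_\eta$ and call $F$ \emph{torsion} if $F_\eta=0$. We write $\hom$ and $\ext^i$ for dimensions, $\chi$ for the Euler form, and $h_F(t)=\chi(\OO(-t),F)$ for the Hilbert function. We write $E\equiv F$ if $\chi(E,-)=\chi(F,-)$. The following facts are standard [CN].
\begin{enumerate}
\item There is an auto-equivalence $F\mapsto F\w$, preserving dimension, with $\Ext^i(E,F)\simeq\Ext^{2-i}(F,E\w)^*$.
\item $H^0(\OO(n))=A_n$ and $H^1(\OO(n))=0$. A 0-dimensional object $Q$ has finite length, no higher cohomology, and $\Ext^1(Q,\OO(n))=0$.
\item Call a 1-dimensional object with no non-zero 0-dimensional subobject a \emph{curve}, and call it \emph{critical} if its proper quotients are 0-dimensional. Two curves are \emph{modifications} of each other if they have a common subobject of finite colength. Each curve $E$ has a finite filtration with critical \emph{factors}, unique up to modification. We have $\Ext^2(E,\OO(n))=0$ for $n\gg0$, and $E\mapsto\bigoplus_n\Ext^1(E,\OO(n))$ is a duality between curves over $A$ and over $A^{op}$.
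\end{enumerate}
For example, each non-zero $b\in A_n$ gives a curve $M_b=\operatorname{coker}(b:\OO(-n)\to\OO)$.

\emph{From now on, $X$ has no strange points}, that is, $\chi(M,Q)=0$ for $M$ torsion and $Q$ 0-dimensional. Define the \emph{multiplicity} of $Q$ to be $\mu(Q)=h^0(Q)$. Then $\chi(F,Q)=\chi(Q,F)=\mu(Q)\rk F$. So $Q\equiv\mu(Q)\delta$ for a fixed rational class $\delta$, and $\delta\w\equiv\delta$.

We use Hilbert schemes and base change as in [AZ01] and [C, section~4]. For flat families $\mathcal E,\mathcal F$ over $T$, there is a complex $\RHom_T(\mathcal E,\mathcal F)$ of vector bundles in degrees $0,1,2$ which computes Ext after any base change and satisfies Serre duality. One obtains it by resolving $\mathcal E$ by objects $\OO(-n)\boxtimes V$ with $n\gg0$. Deformations and obstructions are governed by Ext groups in the usual way.

\begin{prop}\label{pmoduli}
Let $v$ be a numerical class of rank one. The set $\mathcal S$ of torsion-free objects of class $v$ has a coarse moduli space $\mathfrak M_v=H/PGL_\rho$ which is a proper algebraic space. Here $H$ is open in a Hilbert scheme and the action is free.
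\end{prop}
\pf Fix $L_0\in\mathcal S$. For $e\gg0$ and $n\geq n_0$ there are proper inclusions $L_0\w\subset\OO(e)$ and $\OO(-n)\w\subset L_0$. Non-zero maps between torsion-free objects of rank one are injective. So Hilbert functions and Serre duality give $\Ext^2(L,\OO(e))=0=H^2(L(n))$ for all $L\in\mathcal S$. Also $\chi(v,\OO(e))>0$ for $e\gg0$, since $v$ is the class of some $\OO(e_0)$ minus that of a torsion object, whose $\Ext^2$ into $\OO(e)$ has bounded dimension. Thus each $L$ embeds in $\OO(e)$, and $h^0(L(n))\geq h_v(n)$ for $n\geq n_0$.

We claim that $L(d)$ is globally generated for some $d$ independent of $L$. Otherwise choose $L_i\subset\OO(e)$ with $L_i(i)$ not globally generated. Let $K$ be a non-principal ultrapower of $k$. The ultraproducts of the spaces $H^0(L_i(n))$, $n\geq n_0$, form a submodule of $A(e)\otimes K$ with Hilbert function at least $h_v$. It has finitely many generators, of degree at most $d$ say, and these are defined over a finitely generated subalgebra $R\subset K$. By generic flatness [ASZ], we may assume that the corresponding quotient of $A(e)\otimes R$ is $R$-flat. The inclusion $R\subset K$ is represented by $k$-points of $R$ indexed by almost all $i$. At almost all of these points, the generators specialise to sections of $L_i$ generating a subobject with Hilbert function at least $h_v$. That subobject is $L_i$, a contradiction. The claim and generic flatness show that $\mathcal S$ lies in finitely many flat families.

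Lying in $\mathcal S$ is an open condition on the members $E_t$ of a flat family. Indeed, near a member of $\mathcal S$ we have $\Hom(E_t,\OO(e))\neq0$, and the non-zero maps up to scalar form a scheme projective over the base. On this scheme, injectivity is constructible by generic flatness and stable under generisation by semicontinuity, so it is open. It holds on the whole fibre over a member of $\mathcal S$, hence on nearby fibres.

Choose $n$ so that every $L(n)$ is globally generated without higher cohomology, and put $\rho=h_v(n)$. Let $H$ be the open subscheme of the Hilbert scheme of $\OO(-n)^\rho$ consisting of quotients $L\in\mathcal S$ with $k^\rho\simeq H^0(L(n))$. It has finite type. Non-zero maps between members of $\mathcal S$ are isomorphisms, unique up to scalar. So $PGL_\rho\times H\to H\times H$ is the projectivised Hom scheme of the two universal families. It is a proper monomorphism, hence a closed immersion, and the quotient is a separated algebraic space [A74, corollary~6.3]. Finally, the inclusions $L\subset\OO(e)$ lie on finitely many components of the Hilbert scheme of $\OO(e)$. These are projective [C, section~4.2] and map onto $\mathfrak M_v$, so $\mathfrak M_v$ is proper. \eop

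\section{Curves near a point}\label{slocal}

Here we count the modifications of a curve at one point. \emph{From now until theorem~\ref{tmain}, we assume that $A$ is not birationally PI.}

A \emph{point} is a simple 0-dimensional object. We use three results from [C, sections~4 and 5]. The 0-dimensional objects of given multiplicity form a bounded family. The points of multiplicity $m$ form an algebraic space $Y_m$ of finite type and dimension at most one. They are all killed by a non-zero ideal $\mathfrak a_m$, the kernel of the canonical map to the twisted ring.

For points $P,P'$ we have $\chi(P,P')=0$, so
\begin{equation}\label{eext}
\begin{aligned}
\ext^1(P,P')&=\hom(P,P')+\hom(P',P\w),\\ \ext^2(P,P')&=\hom(P',P\w).
\end{aligned}
\end{equation}
Hence $Y_m$ has pure dimension one, and the 0-dimensional objects split into blocks indexed by the $\w$-orbits of points. For a curve $E$ and a 0-dimensional $Q$,
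\begin{equation}\label{edual}
\hom(E,Q)=\ext^1(E,Q)=\ext^1(Q\w^{-1},E).
\end{equation}
We say $E$ \emph{meets} an orbit if some point of the orbit is a quotient of $E$. By (\ref{edual}), this is unchanged by modification, and it holds if and only if some factor of $E$ meets the orbit.

Call a critical curve \emph{special} if some $\mathfrak a_m$ kills it. A critical curve with infinitely many quotients in $Y_m$ is special, since it embeds in their product. Special curves are factors of shifts of the $A/\mathfrak a_m$, so there are countably many up to modification. We call $P\in Y_m$, and its orbit, \emph{regular} if
\begin{itemize}
\item $(Y_m)_{red}$ is smooth at $P$;
\item the $\w$-period $N\leq\infty$ of $P$ equals that of a very general point of its component; and
\item each special curve which meets the orbit of $P$ meets the orbit of every point of that component.
\end{itemize}
All but countably many points are regular. Fix a regular orbit $o=\{P_i=P\w^i\}$.

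\begin{lemma}\label{lquiver}
The block of $o$ is the category of finite dimensional left modules over a complete algebra $\Lambda$, generated by vertex idempotents $e_i$ and elements $x,y$ with $xe_i=e_ix$ and $ye_i=e_{i+1}y$, subject to
$$xy-yx=\Theta.$$
Here $\Theta\in(y)$, and each monomial of $\Theta$ which involves $x$ has degree at least three. The quotient $\Lambda/(y)=\prod_ik[[x]]$ is the completion of $(Y_m)_{red}$ at the $P_i$.
\end{lemma}
\pf By (\ref{eext}) and Gabriel's theorem (compare [VV]), the block is described by a quiver with a loop $x$ at each vertex $i$, an arrow $y$ from $i$ to $i+1$, and one relation from $i$ to $i+1$. The quadratic part of the relation is dual to the Yoneda product, which is non-degenerate by Serre duality. Choose $x$ and $y$ so that $\Lambda/(y)$ is as stated and the parameters $x$ correspond under $\w$. This is possible because $\w^N$ is the identity near $P$ when $N$ is finite.

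The relation then lies in $(y)$. Its quadratic part is $\alpha xy+\beta yx+\gamma y^2$, with $\alpha\beta\neq0$ and with $\gamma=0$ unless $N=1$. The dimension of $\Ext^1(P,P\w)$ is constant as $P$ moves. So the extension of $P_i$ by $P_{i+1}$ given by $y$ deforms over $k[\varepsilon]$, with $x$ acting as $\varepsilon$ on both factors. This forces $\alpha+\beta=0$. \eop

The relation shows that $(y)=y\Lambda=\Lambda y$. For a curve $E$, let $\hat E$ be the inverse limit of its quotients in the block. Let $\Pi(E)$ be the union of the quotients $E'/E$ in the block, over curves $E'\supset E$. By (\ref{edual}), for $Q$ in the block,
\begin{equation}\label{epi}
\hom(\hat E,Q)=\hom(Q\w^{-1},\Pi(E)).
\end{equation}
We say $E$ is \emph{transversal} at $o$ if $\hat E/y\hat E$ is simple. If $\mathcal P_i$ is the family of points near $P_i$, then the length of $\hat E/y\hat E$ is the sum of the orders of vanishing of the determinants of the two-term complexes $\RHom(E,\mathcal P_i)$. So this length is additive in exact sequences of curves. In particular, if $E$ is transversal and is an extension of two curves, then exactly one of them meets $o$, and that one has the same $\hat E$ and $\Pi$ as $E$.

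\begin{lemma}\label{llocal}
Let $E$ be transversal at $o$. Its modifications at $o$ form a chain $\cdots\supset E_{-1}\supset E_0=E\supset E_1\supset\cdots$ of transversal curves, and each $\hat E_l$ is isomorphic to $k[[y]]$ as a $k[[y]]$-module. Suppose $N<\infty$ and put $z=y^N$. Then there are $\lambda\neq0$ and $s\geq2$, independent of $l$, and series $\phi_r(z)$, such that $x$ acts on $\hat E_l$ by
\begin{equation}\label{ex}
x(y^rz^n)=y^r\bigl(\phi_rz^n+n\lambda z^{n+s-1}+O(z^{n+s})\bigr).
\end{equation}
\end{lemma}
\pf By Nakayama's lemma, $\hat E$ is a quotient of $k[[y]]$. It has infinite length, because each proper subobject of finite colength in $E$ has a further quotient by (\ref{edual}). By (\ref{epi}), transversality is equivalent to the simplicity of the part of $\Pi(E)$ killed by $y$. So the dual argument applies to $\Pi(E)$, and the first statement follows.

Say that an operator on $k[[y]]$ has order at least $t$ if it raises the $y$-adic valuation by at least $t$. Then $x$ has order at least $N$. Put $B=[x,z]$ and suppose $B\neq0$. Its order is $Ns$ for some $s\geq2$. We have $[B,y]=[\Theta,z]$, which is a sum of monomials containing $B$ and at least two more letters. So $[B,y]$ has order at least $Ns+2$. Hence $B=\lambda z^s$ plus terms of higher order, with $\lambda$ constant, and (\ref{ex}) follows. Since the $\hat E_l$ are nested, $s$ and $\lambda$ do not depend on $l$.

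Suppose $B=0$. Then the ideal $(z+c)$ is a submodule for every nilpotent parameter $c$, so the quotient $E/E_N$ moves in a curve of quotients of $E$. As $E/E_N$ is the only quotient of its length in the block, some composition factor of these quotients moves, and it specialises to an object of the block. Thus some factor $G$ of $E$ is special and, by semicontinuity, meets $o$. But $G$ is transversal at $o$, so it meets the orbits of only countably many points of the component through $P$. This contradicts regularity. \eop

When $N=\infty$ we put $s=1$.

\begin{prop}\label{plocalcount}
Let $E$ be transversal at $o$. The scheme of subobjects of $E$ whose quotient has length $j$ and lies in the block of $o$ is finite. Its length is the coefficient of $u^j$ in
$$(1-u)^{-1}(1-u^N)^{1-s}.$$
The same holds for the scheme of curves containing $E$.
\end{prop}
\pf Over an artinian local ring $R$, such a subobject is an ideal of $R[[y]]$ which is stable under $x$ and the $e_i$, and whose quotient is free of rank $j$. If $N=\infty$, it must be $(y^j)$. Otherwise write $j=Nn+r$ with $0\leq r<N$. By Weierstrass preparation, the ideal is generated by $g=y^rf(z)$, where $f=z^n+f_1z^{n-1}+\cdots+f_n$ and the $f_i$ are nilpotent. It is stable if and only if $xg\in(g)$. Indeed, in that case $\Lambda g=Rg+y\Lambda g$, so $\Lambda g=R[[y]]g$.

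This gives $n$ equations in the $f_i$. Give $z$ weight 1 and $f_i$ weight $i$. By (\ref{ex}), the initial forms of the equations are, up to the factor $\lambda$, the coefficients of the remainder of $z^sf'$ on division by $f$. They have weights $s,s+1,\ldots,s+n-1$. In characteristic zero, $f$ divides $z^sf'$ only if $f=z^n$, so these forms have an isolated zero. The weighted B\'ezout formula gives the length
$$\frac{s(s+1)\cdots(s+n-1)}{n!},$$
as required. For the last statement, apply the same argument to the dual of $\Pi(E)$, on which $[x,z]$ has the same order. \eop

Call a regular orbit at which $E$ is transversal a \emph{marked} orbit of $E$. We say $E$ is \emph{good} if each of its factors meets a marked orbit. Subcurves, quotient curves and modifications of good curves are good. The next lemma replaces the negativity of the canonical class, which we do not yet know.

\begin{lemma}\label{lfree}
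Let $E$ be good, and let $E'\subseteq E$ be such that $E/E'$ contains no point of a marked orbit. Then $\Hom(E',E\w)=0$. In particular $\Ext^2(E,E)=0$, and $\Ext^1(E,E)\to\Ext^1(E,E/E')$ is surjective.
\end{lemma}
\pf Suppose $G$ is the image of a non-zero map $E'\to E\w$. Then $G$ meets a marked orbit $o$, and $\Pi(G)=\Pi(E')=\Pi(E)$ there. The curve $E\w$ is also transversal at $o$, so $\Pi(E\w)$ is a quotient of $\Pi(G)$. That is, $\Pi(E\w)=\bigcup_lE_l/E_b$ for some $b\leq0$.

By (\ref{ex}), $E_l/E_{l+n}\simeq E_{l'}/E_{l'+n}$ if and only if either $l=l'$, or $l\equiv l'$ modulo $N$ and $n\leq N(s-1)$. For $N=\infty$, only the first case occurs. The dimension of Hom between uniserial modules is the number of $n\geq1$ for which the length $n$ quotient of the first is isomorphic to the length $n$ submodule of the second.

Take $Q=E_{-L}/E_0$ with $L\gg0$. Then $\hom(\hat E,Q)=s-1$. On the other hand $\hom(Q,\Pi(E\w))=s$, the extra map having image of length $L+b$. This contradicts (\ref{epi}). The remaining statements follow from Serre duality. \eop

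\section{A Bertini theorem}\label{sbertini}

We now find a critical curve in the class of a hypersurface section which is transversal to all points.

\begin{thm}\label{tbertini}
Suppose $X$ has points of multiplicities $m$ and $m'$, possibly equal. There are $n>0$ and a critical curve $M\equiv[\OO]-[\OO(-n)]$ such that every orbit met by $M$ is marked. Moreover $M$ meets two distinct orbits, of multiplicities $m$ and $m'$.
\end{thm}
\pf We first choose a pencil without fixed components. Fix $0\neq a\in A_1$ and let $G_1,\ldots,G_r$ be the factors of $M_a$. The factors of $M_{a^n}$ are the $G_j(-i)$ with $0\leq i<n$. For each $G_j$ which meets an orbit, choose one such orbit, and let $\Sigma$ be the countable set of all shifts of the points in the chosen orbits. Choose regular points $P,P'$ of multiplicities $m,m'$, in distinct orbits disjoint from $\Sigma$. Let $P[\varepsilon]$ denote the first order thickening of $P$ along $(Y_m)_{red}$.

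For $n\gg0$, the action of $A_n$ on the degree zero parts of $P[\varepsilon]$, $P'[\varepsilon]$ and $P''$ can be prescribed arbitrarily, subject to $\varepsilon$-linearity. Here $P''$ is any other point of bounded multiplicity, and $n$ can be chosen independently of $P''$. This is uniform Serre vanishing for the kernels of a bounded family of 0-dimensional quotients of $\OO$. Let $b$ be very general among the elements of $A_n$ killing fixed non-zero sections of $P$ and $P'$. Then $M_b$ is transversal at the orbits of $P$ and $P'$, and it meets no orbit in $\Sigma$.

Suppose $G=G_j$ meets no orbit, so that $G$ is a simple object. Its shifts are pairwise non-isomorphic, so $\Hom(M_a,G(t))=0$ for $t\gg0$. Hence $h_G$ is eventually non-decreasing and tends to infinity. Only finitely many of the spaces $H^0(G(-i))$, $i\geq0$, are non-zero. For $n\gg0$, each non-zero $g\in H^0(G(-i))$ satisfies $gA_n=H^0(G(n-i))$. Counting dimensions of pairs $(g,b)$ with $gb=0$ shows that $\Hom(M_b,G(-i))=0$ for $0\leq i<n$. The same argument for the dual left module gives $\Hom(G(-i),M_b)=0$.

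\begin{lemma}\label{lpencil}
For very general $t\in k$, the curve $M_{b-ta^n}$ is good, and its factors are numerically equivalent modulo $\delta$.
\end{lemma}
\pf Let $t$ first be an indeterminate, and put $\mathcal M=A[t]/(b-ta^n)A[t]$. Its localisation $\mathcal M_\eta$ has the form $D[t]/(u-t)D[t]$, which is a simple $D[t]$-module. Take a filtration of $\mathcal M$ whose factors are critical over $k(t)$. All factors but one are torsion as $A$-modules. Such a factor is a quotient of $G'[t]$ for a noetherian torsion module $G'$. So it is generically a modification of a constant curve $G$, which is then a factor of every member of the pencil, including $M_{a^n}$.

If there is more than one factor, then the top or the bottom one is of this kind. If $G$ meets an orbit, then $M_b$ meets an orbit in $\Sigma$. If not, then semicontinuity gives a non-zero map $M_b\to G$ or $G\to M_b$. We have excluded all of these, so $\mathcal M$ is critical over $k(t)$.

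Now let $k_0\subset k$ be a countable algebraically closed field of definition, and take $t\in k$ very general. A subobject of $M_{b-ta^n}$ stable under $\operatorname{Aut}(k/k_0(t))$ is defined over $k_0(t)$. So this group permutes the factors transitively, up to modification. Conjugate objects lie in one irreducible family, so are numerically equivalent. The simple zero at $P$ of the determinant of $\RHom(M_b,\mathcal P_0)$ persists under deformation, so $M_{b-ta^n}$ has a marked orbit. One factor meets this orbit, and its conjugates meet the conjugate orbits, which are also marked. \eop

We return to the theorem, and let $E$ be the curve in the lemma. We may take $n$ so large that $\chi(E,E)=2\chi(\OO)-\chi(\OO(n))-\chi(\OO(-n))<0$. By lemma~\ref{lfree}, $E$ has a versal family over a smooth variety $U$. Let $M$ be a very general member.

The marked orbits of $E$ deform to marked orbits of $M$. A subcurve of $M$ specialises to a subcurve of $E$ which meets the corresponding marked orbits. Hence $M$ is good, and the classes of its factors are positive multiples of that of $M$, modulo $\delta$. Since $M$ is very general, each quotient of $M$ spreads out over an \'etale neighbourhood in $U$.

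Suppose $0\to G'\to M\to G''\to0$ is an exact sequence of curves. As it spreads out, the map $\Ext^1(M,M)\to\Ext^1(G',G'')$ is zero. But this map is surjective, by lemma~\ref{lfree} applied to $G'\subset M$ and to $G''$. So $\chi(G',G'')\geq0$, which contradicts $\chi(M,M)<0$. Thus $M$ is critical.

Suppose $M$ meets an unmarked orbit. Then it has a quotient $Q$ in that block which is a non-regular point, a sum $P_1\oplus P_1\w^i$, or a thickening $P_1[\varepsilon]$. As $Q$ spreads out, it stays in one of countably many families, of dimension $0$ in the first case and $1$ in the others. The image of $\Ext^1(M,M)\to\Ext^1(M,Q)$ has at most this dimension. But the map is surjective by lemma~\ref{lfree}, and $\ext^1(M,Q)=\hom(M,Q)\geq\dim\End Q$, which is larger. This contradiction completes the proof. \eop

\section{Counting modifications}\label{scount}

In this section, we compare the local count with a Chern number, and so relate the points of $X$ to its canonical class.

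\begin{thm}\label{tcount}
Suppose $X$ has no strange points, is not birationally PI, and has a point. Then all points have the same multiplicity $m$. For $M$ as in theorem~\ref{tbertini}, we have
$$M\w\equiv M-em\delta,$$
where $e\geq2$ is the length of the scheme of simple quotients of $M$. In particular, the canonical degree is negative: $h_{\OO}(t)-h_{\OO\w}(t)$ grows linearly with positive slope.
\end{thm}
\pf Let $\beta$ be the class of $M$ and put $d=1-\chi(\beta,\beta)$. The curve $M$ meets finitely many orbits of each multiplicity. Write $\mu_o,N_o,s_o$ for the invariants of these orbits, and let $m$ be the greatest common divisor of the $\mu_o$. Put
$$f(q)=\prod_o(1-q^{\mu_o})^{-1}(1-q^{\mu_oN_o})^{1-s_o}=\sum_ja(j)q^j.$$
Let $M'$ be any modification of $M$. By proposition~\ref{plocalcount}, $a(j)$ is the length of the scheme of subobjects of $M'$ with quotient of multiplicity $j$. It is also the length of the corresponding scheme of curves containing $M'$. By lemma~\ref{lfree}, $M'$ has a smooth deformation space of dimension $d$.

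\emph{A complete family of curves.} A non-split extension $L$ of a critical curve $C$ by $\OO(l)$ is torsion-free, because $\Ext^1(Q,\OO(l))=0$ for 0-dimensional $Q$. For $l\gg0$ we have $r:=-\chi(\beta,\OO(l))>0$, so every critical $C$ of class $\beta$ has such an extension. Fix one such $l_0$ and the corresponding extensions $L$. For $l\gg l_0$, Hilbert functions give $\Hom(\OO(l),L\w)=0$, and we have $\Ext^1(\OO(l),\OO(l_0)\w)=0$. Hence $\Ext^2(C,\OO(l))=0$ for all these $C$. Fix such an $l$.

Let $T$ be the space of inclusions $\OO(l)\subset L$, with $L$ torsion-free of class $[\OO(l)]+\beta$. It is projective over the space of proposition~\ref{pmoduli}, so it is proper. The quotients $C=L/\OO(l)$ form a flat family $\mathcal C$ of curves of class $\beta$. Near the points where $C$ is a modification of $M$, the space $T$ is the $\PP^{r-1}$-bundle $\PP(\Ext^1(C,\OO(l)))$ over the deformation space of $C$. Let $T_0$ be the union of the components of $T$ through these points. Let $h$ be the rational multiple of $c_1(\mathcal C_t)$, for a fixed large degree $t$, which restricts to the hyperplane class on the fibres. Define
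$$p(F)=\int_{T_0}h^{r-1}\,c_d\bigl(-\RHom_{T}(F,\mathcal C)\bigr).$$
On a smooth projective model of $T_0$, the numerical class of $\RHom(F,\mathcal C)$ depends linearly on the numerical class of $F$. So
$$p_1(j)=p(\beta-j\delta)\qquad\text{and}\qquad p_2(j)=p(\beta\w^{-1}+j\delta)$$
are polynomials in $j$. Below, $j$ is a multiple of $m$. In both cases the complex has rank $1-d$.

\emph{Large $j$.} Choose $n_1$ so that every $C(n_1)$ is globally generated. For $j\gg0$, there is a modification $F$ of $M$ of class $\beta-j\delta$ with $H^0(F\w(n_1))=0$. Then $\Ext^2(F,C)=\Hom(C,F\w)^*=0$ for all $C$. So $\RHom(F,\mathcal C)$ is a map of bundles $V^0\to V^1$, whose ranks differ by $d-1$. A non-zero map $F\to C$ is injective with 0-dimensional cokernel. The scheme of lines in the kernel of $V^0\to V^1$ is therefore a $\PP^{r-1}$-bundle over the scheme of curves containing $F$ with quotient of multiplicity $j$. It has the expected dimension and lies over the smooth locus of $T_0$. The Porteous formula [Ful, section~14.4] gives
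\begin{equation}\label{ep1}
p_1(j)=a(j)\qquad(j\gg0).
\end{equation}
Next let $F$ be a modification of $M\w^{-1}$ of class $\beta\w^{-1}+j\delta$. For $j\gg0$ we have $h^0(F(n_1))>h^0(C(n_1))$, so $\Hom(F,C)=0$ for all $C$. The dual complex $\RHom(\mathcal C,F\w)$ now has two terms. A non-zero map $C\to F\w$ has 0-dimensional cokernel, so it is injective by Hilbert functions. As before,
\begin{equation}\label{ep2}
p_2(j)=(-1)^da(j)\qquad(j\gg0).
\end{equation}

\emph{Comparing $p_1$ and $p_2$.} Both polynomials are non-zero, so they do not vanish for $j\ll0$. Now $p(F)=0$ whenever $\Hom(F,C)$ and $\Ext^2(F,C)$ vanish for all $C$, since then $-\RHom(F,\mathcal C)$ is a bundle of rank $d-1$.

For $p_1$ and $j\ll0$, we have $\Hom(F,C)=0$. So some modification of $M\w$ is a quotient of some $C$. For $p_2$ and $j\ll0$, we can choose $F$ with $\Ext^2(F,C)=0$. So some modification of $M\w^{-1}$ embeds in some $C$. Thus both $\beta-\beta\w$ and $\beta\w-\beta$ are classes of torsion objects, modulo $\delta$. The sum of these two objects has bounded Hilbert function, so they are 0-dimensional. Hence $\beta\w\equiv\beta-\kappa\delta$ for some $\kappa$, and
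\begin{equation}\label{esym}
p_2(j)=p_1(-\kappa-j).
\end{equation}

\emph{Conclusion.} By (\ref{ep1}), $a(j)$ grows polynomially, so the product $f$ is finite. It is then a rational function without zeros. By (\ref{ep1}) again, its poles satisfy $q^m=1$. Therefore $\mu_o=m$ and $N_o\in\{1,\infty\}$ for all $o$. Since $M$ can be chosen to meet orbits of any two given multiplicities, all points have multiplicity $m$.

We now have $f=(1-q^m)^{-e}$ with $e=a(m)\geq2$. So
$$p_1(mj)=\binom{j+e-1}{e-1},$$
and $p_1$ has roots $-m,\ldots,-(e-1)m$. By (\ref{ep1}), (\ref{ep2}) and (\ref{esym}), this set is invariant under $j\mapsto-\kappa-j$. Hence $\kappa=em$. Finally, $g=h_{\OO}-h_{\OO\w}$ satisfies $g(t)-g(t-n)=\kappa$. \eop

\section{The surface of ideals of points}\label{ssurface}

Suppose now that $A$ has a point module, so that $m=1$. In this section, we show that the point scheme $Y$ is anticanonical and lies on a commutative rational surface. For $y\in Y$, write $0\to I_y\to\OO\to P_y\to0$.

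Let $I,I'$ be torsion-free of class $[\OO]-\delta$. Theorem~\ref{tcount} and comparison of Hilbert functions show that there are no non-zero maps $\OO\to I$, and none from $\OO$ or $I'$ to $\OO\w$ or $I\w$. Hence
$$\RHom(\OO,\OO)=k,\qquad\RHom(\OO,I)=0,\qquad\Ext^2(I,I')=\Ext^2(I,\OO)=0.$$
Also $\chi(I,I')=-1$ and $\chi(I,\OO)=0$. So $S=\mathfrak M_{[\OO]-\delta}$ is smooth and proper of dimension two, hence projective, with tangent spaces $\Ext^1(I,I)$. As $\chi(P_y,I)=1$, there is a universal family $\II$. We normalise it so that the line bundle $\lambda_y=\det\RHom(P_y,\II)$ is trivial for one $y$. Then every $\lambda_y$ is numerically trivial.

The complex $\RHom(\II,\OO)$ is a square matrix of corank at most one. Its degeneracy scheme is $Y$, which is therefore a divisor on $S$. The complex $\mathcal W=\RHom(\II_s,\II_t)$ on $S\times S$ has two terms and rank $-1$, and its degeneracy scheme is the diagonal $\Delta$. Near $\Delta$ it is the map $\OO\to\OO^2$ given by equations for $\Delta$. Hence, for some line bundle $\LL$,
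\begin{equation}\label{eW}
\mathcal W\simeq I_\Delta\otimes\LL[-1].
\end{equation}
In particular $S$ is connected. Indeed, for $I$ in another component, $\RHom(I,\II)[1]$ would be a line bundle numerically equivalent to a twisted ideal sheaf of a point. Taking determinants, and using Serre duality for the last formula, we find
\begin{equation}\label{eL}
\LL|_\Delta=K_S^{-1},\qquad\LL|_{y\times S}=\lambda_y,\qquad\LL|_{S\times y}=\OO_S(Y)\otimes\lambda_{y'}^{-1},
\end{equation}
where $P_{y'}=P_y\w^{-1}$.

By Rogalski and Zhang [RZ], the map from $A$ to the twisted homogeneous co-ordinate ring of $Y$ is surjective in large degree. Moreover, the tails of that ring are the coherent sheaves on $Y$. Let $J$ be the kernel of the map, and $i_*:\operatorname{coh}Y\to X$ the inclusion.

\begin{prop}\label{panti}
We have $J\simeq\w$ as right modules. Moreover $H^0(\OO_Y)=H^1(\OO_Y)=k$, and $\OO_Y$ is the dualising sheaf of $Y$.
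\end{prop}
\pf Suppose $H^1(\OO_Y)=0$. Then each component $\Gamma$ of $Y$ is a $\PP^1$. Restricting $\LL$ to $\Gamma\times\Gamma$, (\ref{eL}) gives $(K_S+Y)\cdot\Gamma=0$. So $\chi(\OO_Y)=0$, which is absurd. Thus $H^1(\OO_Y)\neq0$. Since $H^1(\OO)=0$, we get $H^2(J)\neq0$, and so an injection $J\to\OO\w$.

The number $e$ in theorem~\ref{tcount} is the degree on $Y$ of the determinant of the two-term complex $\RHom(M,P_y)$. This depends only on the class of $M$, so it equals $h_{i_*\OO_Y}(t)-h_{i_*\OO_Y}(t-n)$. Hence $h_{\OO\w}-h_J$ is bounded, and the cokernel $Q$ of $J\to\OO\w$ is 0-dimensional. As $Y$ has no embedded points, $\Ext^1(Q,J)=0$, so $Q=0$. Both graded modules are saturated, so $J\simeq\w$. The cohomology of $\OO_Y$ follows.

The left action on $J$ gives an injective graded map $A\to\End(\w_A)=A$, which must be an automorphism $\varphi$. So $F\otimes J=F^\varphi\w$ is an auto-equivalence, and there is a natural triangle
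\begin{equation}\label{etri}
F\otimes J\longrightarrow F\longrightarrow i_*Li^*F.
\end{equation}
The first map vanishes on objects killed by $J$. By naturality, the map $\Ext^1(i_*G,J)\to\Ext^1(i_*G,\OO)$ is zero for every sheaf $G$ on $Y$. Therefore $\Hom(G,\OO_Y)=\Ext^1(i_*G,\OO\w)=H^1(G)^*$. \eop

\begin{thm}\label{trational}
The surface $S$ is rational, $Y\in|-K_S|$, and $\LL=K_S^{-1}\boxtimes\OO_S$.
\end{thm}
\pf Let $I\in S\setminus Y$. A non-split extension of a point by $I$ would be torsion-free of class $[\OO]$. It would then have a section and be isomorphic to $\OO$, putting $I$ in $Y$. So $\Ext^1(I,P_y)=0$ for all $y$, and $Li^*I$ is a line bundle. By contrast, $Li^*I_y$ is an extension of the ideal sheaf of $y$ by the skyscraper sheaf $P_y\otimes J$.

We claim that the morphism $S\to\Pic Y$ given by $I\mapsto\det Li^*I$ is constant. This is clear if $\Pic^0Y$ is affine. Otherwise $Y$ has a component $Y_0$ of positive geometric genus. By proposition~\ref{panti} there is a non-zero map $\OO_{Y_0}\to\OO_Y$, so $Y=Y_0$ is a smooth elliptic curve. If the morphism is not constant, then some $I$ has trivial determinant. Since $\RHom(I,J)=\RHom(\OO,I)^*[-2]=0$, we have $\Hom(I,\OO)=\Hom(Li^*I,\OO_Y)$. This forces $I=I_y$ for some $y$, and then $P_y\otimes J\simeq P_y$. So $\Ext^1(P_y,P_y)$ has dimension two. But it is the tangent space of $Y$, a contradiction. The claim follows.

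For $I\notin Y$, the triangle (\ref{etri}) gives an exact sequence
$$0\to\Ext^1(I,I^\varphi\w)\xrightarrow{\ \pi\ }\Ext^1(I,I)\to H^1(\OO_Y)\to\Ext^2(I,I^\varphi\w).$$
The middle map is zero by the claim. So $\pi$ is an isomorphism, and $I^\varphi\simeq I$ by Serre duality. Hence $\II^\varphi\simeq\II\otimes\ell$, where $\ell$ is numerically trivial by our normalisation, and $\pi$ extends to a map $\Omega_S\otimes\ell\to T_S$. It has a kernel at $I_y$, because $Li^*I_y$ has non-scalar endomorphisms. Thus $-2K_S$ is numerically equivalent to a non-zero effective divisor supported on $Y$. So $S$ is birationally ruled over a curve $B$, and $Y$ dominates $B$.

By the claim and the seesaw principle, $\det\RHom(\II,P_y)$ does not depend on $y$. So every $\lambda_y$ is trivial. The morphism $S\to\Pic S$ given by $s\mapsto\LL|_{s\times S}$ factors through $B$ and is constant on $Y$, so it is constant. Now (\ref{eL}) gives $\LL=\OO_S(Y)\boxtimes\OO_S$ and $Y\in|-K_S|$. The connecting map $H^1(\OO_Y)\to H^2(K_S)$ is onto, hence an isomorphism, so $H^1(\OO_S)\to H^1(\OO_Y)$ is zero. But $H^1(\OO_B)$ injects into $H^1(\OO_Y)$. Therefore $B\simeq\PP^1$. \eop

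\section{Birationally ruled}\label{sruled}

In this last section, we carry a ruling from $S$ over to $X$.

We first recall Van den Bergh's construction [VdB12] at the generic point. Let $K_0,K_1$ be function fields of curves, and let $W$ be a $k$-central $(K_0,K_1)$-bimodule of dimension two on each side. Put $W_0=W$, $W_{n+1}=W_n^*$ and $K_{n+2}=K_n$. The $\Z$-algebra $\mathbb S(W)$ is generated by the $W_n$, subject to the vanishing of the images of the units $K_n\to W_n\otimes W_{n+1}$. Its component $\mathbb S(W)_{mn}$ has dimension $n-m+1$ on each side. Any such $W$ extends to a locally free sheaf bimodule of rank two, and so defines a ruled surface. The function division ring of that surface consists of the fractions $ab^{-1}$ with $a,b\in\mathbb S(W)_{0n}$.

\begin{lemma}\label{lruled}
Let $\xi,\xi'\in D\setminus k$. Let $V,V'\subset D$ be subspaces of the same finite dimension $a\geq3$, with $1\in V$. Suppose that $\xi,\xi',V,V'$ generate $D$, and that $V''=V+V\xi'+V'+\xi V'$ has dimension at most $a+2$. Then $A$ is birationally ruled over $\PP^1$.
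\end{lemma}
\pf Put $K_0=k(\xi)$ and $K_1=k(\xi')$. The $a$ independent relations $\xi\otimes v'-1\otimes\xi v'$ show that $\dim_{K_0}K_0V''\leq2$. Similarly $V''K_1$ has dimension at most two over $K_1$.

Suppose $K_0V=K_0$. As $2a>a+2$, we have $V\cap V\xi'\neq0$, so $\xi'\in K_0$. Then $V+V\xi'\subset K_0$ has dimension at least $a+1$, so the image of $V''$ in $D/K_0$ has dimension at most one. This image contains those of $V'$ and $\xi V'$, which forces $V'\subset K_0$. Then $D=K_0$ is commutative, a contradiction. So $K_0V=K_0V''$ has dimension two and is stable under right multiplication by $\xi'$. By the symmetric argument, $V'K_1=V''K_1$ has dimension two and is stable under left multiplication by $\xi$. Both spaces therefore equal the bimodule $W=K_0V''K_1$, which contains $1$ and generates $D$.

We construct compatible embeddings of the $K_n$ and $W_n$ in $D$, for $n\geq0$. Given those of $K_n$, $K_{n+1}$ and $W_n$, the kernel of multiplication $W_n\otimes_{K_{n+1}}D\to D$ is a one-dimensional right $D$-space. Let $w_1\otimes d_1+w_2\otimes d_2$ span it, where $w_1,w_2$ is a right basis of $W_n$. The left action of $K_n$ on this kernel embeds $K_{n+2}$ in $D$. Sending the dual basis to $d_1,d_2$ defines a bimodule map $W_{n+1}\to D$ which satisfies the relation. It is injective, since the kernel contains no non-zero pure tensor. As $d_2d_1^{-1}=-w_2^{-1}w_1$, induction shows that $W_nW_n^{-1}$ generates $D$ for every $n$.

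Let $B_{mn}\subset D$ be the image of $\mathbb S(W)_{mn}$. Suppose $B_{m,n+1}=B_{mn}W_n$ has the same dimension over $K_m$ as $B_{mn}$. Then $B_{mn}$ is stable under $W_nW_n^{-1}$, hence under $D$. So $D$ is finite dimensional over the field $K_m$, and is PI. We conclude that the dimensions increase strictly, and $\mathbb S(W)_{mn}\simeq B_{mn}$. Linear growth gives the Ore condition, so the fractions formed from the $B_{0n}$ are a division ring. It contains $W$, so it is $D$. \eop

To find $V$ and $V'$, we use the functor $\Phi:D^b(S)\to D^b(X)$ given by $\Phi(G)=R\Gamma(S,\II\otimes G)$. Resolving $\II$ by objects $\OO(-n)\boxtimes\mathcal V$ and using Serre duality on $S$, we see that $\Phi$ has right adjoint $R(F)=\RHom(\II,F)\otimes K_S[2]$. By (\ref{eW}) and theorem~\ref{trational}, $R\Phi(G)$ is naturally the cone of $R\Gamma(G)\otimes\OO_S\to G$. So $\Phi(\OO_S)=0$, and $R\Phi$ is isomorphic to the identity on
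$$\mathcal A=\{G\in D^b(S):R\Gamma(G)=0\}.$$
Hence $\Phi$ is fully faithful on $\mathcal A$ [J, lemma~A1.1.1]. We also have $\RHom(\OO,\Phi G)=0$ and $I_y=\Phi(\mathfrak m_y)[1]$, where $\mathfrak m_y$ is the ideal sheaf of $y$ in $S$. Finally, $R(\OO)=\mathcal N[1]$, where $\mathcal N\in\mathcal A$ is the cokernel of a square matrix with determinant $Y$.

\begin{lemma}\label{ltorsion}
\begin{enumerate}
\item Let $F\in D^b(X)$. If $\RHom(P_y,F)=0$ or $\RHom(F,P_y)=0$ for infinitely many $y$, then $F_\eta=0$. If $\RHom(P_y,F)=k[-2]$ for infinitely many $y$, then $F_\eta\simeq D$.
\item Let $Z\subset S$ be an effective divisor with $H^1(\OO_Z)=0$, and let $G\in\mathcal A$ be a line bundle on $Z$. Then $\Phi(G)_\eta=0$.
\end{enumerate}
\end{lemma}
\pf (1) For all but finitely many $y$, the point $P_y$ embeds in no cohomology object $F^j$ of $F$. The spectral sequence for $\RHom(P_y,F)$ then degenerates. So $\rk F^j=\chi(P_y,F^j)\leq\ext^{j+2}(P_y,F)$, and the statements follow using Serre duality.

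(2) As $\chi(G)=0<\chi(\OO_Z)$, the degree of $G$ is negative on some component $\Gamma\simeq\PP^1$. It equals $-1$, because $H^1(G|_\Gamma)=0$. The kernel of $G\to G|_\Gamma$ is a line bundle on $Z-\Gamma$ lying in $\mathcal A$. By induction we may assume $G=\OO_\Gamma(-1)$.

Embed $\II|_\Gamma$ in some $\OO(e)\boxtimes\OO_\Gamma(b)$. Then $\bigoplus_jH^0(\Phi\OO_\Gamma(j))_\eta$ is a graded right ideal of the domain $D[t_0,t_1]$. By our normalisation, $\Phi\OO_\Gamma(j)$ has rank $j+1$, and it lies in $X$ for $j\gg0$. A non-zero element for $j=-1$ would give dimension at least $j+2$ for all $j$. So $H^0(\Phi G)$ is torsion, and $H^1(\Phi G)$ is torsion too, since $\Phi G$ has rank zero. \eop

Call a divisor $\Gamma$ on $S$ \emph{admissible} if $\OO_S(-\Gamma)\in\mathcal A$, and $\OO_S(\Gamma)$ is globally generated with no higher cohomology. Put $L_\Gamma=\Phi(\OO_S(-\Gamma))[1]$.

\begin{lemma}\label{lmaps}
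Let $\Gamma$ be admissible. Then $(L_\Gamma)_\eta\simeq D$, and $\RHom(L_\Gamma,\OO)=H^0(\mathcal N(\Gamma))$ has dimension $\Gamma^2+2$. Every non-zero map $L_\Gamma\to\OO$ becomes an isomorphism at $\eta$. So does every non-zero map $L_\Gamma\to L_{\Gamma'}$, if $\Gamma'$ is admissible and $\OO_S(\Gamma'-\Gamma)\in\mathcal A$.
\end{lemma}
\pf We have
$$\RHom(P_y,L_\Gamma)=\RHom(I_y,L_\Gamma)[-1]=\RHom(\mathfrak m_y,\OO_S(-\Gamma))[-1]=k[-2],$$
which gives the first statement. By adjunction, $\RHom(L_\Gamma,\OO)=R\Gamma(\mathcal N(\Gamma))$. As $\mathcal N\in\mathcal A$, we may compute this on a general member of $|\Gamma|$, where we get a sheaf of length $Y\cdot\Gamma=\Gamma^2+2$. The last statement follows from lemma~\ref{ltorsion}(2).

A non-zero map $L_\Gamma\to I_y$ comes from a divisor $Z\in|\Gamma|$ through $y$. Choose a component $Z_0$ of $Z$ through $y$. Then $\mathfrak m_y/\OO_S(-Z)$ is an extension of $\OO_{Z_0}(-1)$ by a line bundle on $Z-Z_0$ lying in $\mathcal A$. So the map is an isomorphism at $\eta$. In particular, $\RHom(L_\Gamma,I_y)=H^0(\mathfrak m_y(\Gamma))$ is a hyperplane in $\Hom(L_\Gamma,\OO)$, and $\RHom(L_\Gamma,P_y)=k$.

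Now take a non-zero $u:L_\Gamma\to\OO$. If it factors through some $I_y$, we are done. If not, it induces isomorphisms on $\RHom(-,P_y)$ for all $y$, and lemma~\ref{ltorsion}(1) applies to its cone. \eop

\begin{thm}\label{tmain}
Let $\Proj A$ be a smooth projective surface with no strange points. If $A$ has a point module, then $A$ is birationally PI or birationally ruled over $\PP^1$.
\end{thm}
\pf We assume that $A$ is not birationally PI, so all of the above applies. Either $S=\PP^2$, or there is a birational morphism $S\to\mathbb F_n$. In the first case let $\ell$ be a line. In the second, let $F$ be a fibre, and let $G$ be the pull-back of $\sigma+(n+1)F$, where $\sigma$ is a section with $\sigma^2=-n$. The divisors $\ell,2\ell$, respectively $F,G-F,G,G+F$, are admissible. We obtain a strong exceptional collection in $D^b(X)$,
$$(L_{2\ell},L_\ell,\OO),\qquad\text{respectively}\qquad(L_{G+F},L_G,L_F,\OO).$$
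Identify each $(L_\Gamma)_\eta$ with $D$ in any way. By lemma~\ref{lmaps}, the Hom spaces of the collection become subspaces of $D$.

We claim that these subspaces generate $D$. Let $D'$ be the division subalgebra they generate, and let $\mathcal B$ be the admissible subcategory generated by the collection. It contains $I_y$, and so $P_y$, for all $y\in Y$ off the exceptional locus of $S\to\mathbb F_n$. There are infinitely many such $y$, since $Y\cdot F=2$. By lemma~\ref{ltorsion}(1), the left orthogonal of $\mathcal B$ vanishes at $\eta$.

Write an element of $D$ as $ab^{-1}$, with $a,b:\OO(-j)\to\OO$. Both maps factor through the projection of $\OO(-j)$ to $\mathcal B$, and the projection map is an isomorphism at $\eta$. By tilting theory, $\mathcal B$ is the derived category of the endomorphism algebra of the collection. The functor $(-)_\eta$ on $\mathcal B$ is the derived tensor product with a bimodule defined over $D'$. So $ab^{-1}\in D'$, proving the claim.

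Suppose first that $S$ maps to $\mathbb F_n$. Choose the identifications so that
$$\Hom(L_F,\OO)=k+k\xi,\qquad\Hom(L_{G+F},L_G)=k+k\xi',\qquad1\in V:=\Hom(L_G,\OO).$$
Put $V'=\Hom(L_{G+F},L_F)$. Both $V$ and $V'$ have dimension $a=G^2+2\geq4$, and $V''$ lies in $\Hom(L_{G+F},\OO)$, which has dimension $a+2$. The Koszul sequence
$$0\to\OO_S(-G-F)\to\OO_S(-G)^2\to\OO_S(F-G)\to0$$
and the vanishing of $\Ext^1(L_{G-F},\OO)$ show that $\Hom(L_{G+F},\OO)=V+V\xi'$. Also $\Hom(L_G,L_F)\subset V$. So $\xi,\xi',V,V'$ generate $D$, and lemma~\ref{lruled} applies.

Finally suppose $S=\PP^2$. Put $V=\Hom(L_\ell,\OO)$ and $V'=\Hom(L_{2\ell},L_\ell)$, both of dimension three. As $H^1(\mathcal N)=0$, Castelnuovo-Mumford regularity gives $\Hom(L_{2\ell},\OO)=VV'$. Fix $y\in Y$ and put $U=\Hom(L_\ell,I_y)\subset V$, which has dimension two. The spaces $\Hom(L_\ell,P_y)$ and $\Hom(L_{2\ell},P_y)$ have dimension one, so some two-dimensional $U'\subset V'$ induces zero between them. Choose the identifications so that $U=k+k\xi$ and $U'=k+k\xi'$. Then $V''=VU'+UV'$ lies in $\Hom(L_{2\ell},I_y)$, which has dimension five. Lemma~\ref{lruled} applies again, and the theorem is proved. \eop

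\vspace{5mm}
\noindent\textbf{\large References}

\begin{itemize}
\item[{[A74]}] M. Artin, ``Versal deformations and algebraic stacks'', \emph{Invent. Math.} \textbf{27} (1974), p.165-189
\item[{[A97]}] M. Artin, ``Some problems on three-dimensional graded domains'', London Math. Soc. Lecture Note Ser. \textbf{238} (1997), p.1-19
\item[{[ASZ]}] M. Artin, L. Small, J. Zhang, ``Generic flatness for strongly noetherian algebras'', \emph{J. Algebra} \textbf{221} (1999), p.579-610
\item[{[ATV]}] M. Artin, J. Tate, M. Van den Bergh, ``Some algebras associated to automorphisms of elliptic curves'', The Grothendieck Festschrift vol.~1, Birkh\"auser (1990), p.33-85
\item[{[AZ01]}] M. Artin, J. Zhang, ``Abstract Hilbert schemes'', \emph{Algebr. Represent. Theory} \textbf{4} (2001), p.305-394
\item[{[C]}] D. Chan, ``Twisted rings and moduli stacks of `fat' point modules in non-commutative projective geometry'', \emph{Adv. Math.} \textbf{229} (2012)
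\item[{[CN]}] D. Chan, A. Nyman, ``Non-commutative Mori contractions and $\PP^1$-bundles'', \emph{Adv. Math.} \textbf{245} (2013), arXiv:0904.1717
\item[{[ES]}] G. Ellingsrud, S. A. Str{\o}mme, ``Towards the Chow ring of the Hilbert scheme of $\PP^2$'', \emph{J. Reine Angew. Math.} \textbf{441} (1993), p.33-44
\item[{[Ful]}] W. Fulton, ``Intersection theory'', 2nd edition, Springer (1998)
\item[{[J]}] P. Johnstone, ``Sketches of an elephant'', vol.~1, Oxford University Press (2002)
\item[{[NS]}] T. Nevins, J. T. Stafford, ``Sklyanin algebras and Hilbert schemes of points'', \emph{Adv. Math.} \textbf{210} (2007), arXiv:math/0310045
\item[{[PT]}] R. Pandharipande, R. Thomas, ``Stable pairs and BPS invariants'', \emph{J. Amer. Math. Soc.} \textbf{23} (2010), p.267-297
\item[{[R]}] E. Rains, ``The birational geometry of noncommutative surfaces'', arXiv:1907.11301
\item[{[RSS]}] D. Rogalski, S. Sierra, J. T. Stafford, ``Some noncommutative minimal surfaces'', arXiv:1807.09889
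\item[{[RZ]}] D. Rogalski, J. Zhang, ``Canonical maps to twisted rings'', \emph{Math. Z.} \textbf{259} (2008), p.433-455
\item[{[VdB01]}] M. Van den Bergh, ``Blowing up of non-commutative smooth surfaces'', \emph{Mem. Amer. Math. Soc.} \textbf{154} (2001)
\item[{[VdB12]}] M. Van den Bergh, ``Non-commutative $\PP^1$-bundles over commutative schemes'', \emph{Trans. Amer. Math. Soc.} \textbf{364} (2012), arXiv:math/0102005
\item[{[VV]}] M. Van den Bergh, M. Van Gastel, ``Graded modules of Gelfand-Kirillov dimension one over three-dimensional Artin-Schelter regular algebras'', \emph{J. Algebra} \textbf{196} (1997), p.251-282
\end{itemize}

\end{document}
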